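\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}\newcommand{\X}{\mathbb X}\newcommand{\bS}{\mathbf S}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\oD}{\overline D}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spa}{Spa}
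\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Inj}{Inj}\DeclareMathOperator*{\colim}{colim}

\title{Finiteness and Rank of the $K(n)$-Local Stable Cohomotopy
of Classifying Spaces of Discrete Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a discrete group whose classifying space for proper actions has a finite model. We show that, at every prime $p$ and height $n$, the cohomology of $BG$ with coefficients in the $K(n)$-local sphere is a finitely generated $\Z_p$-module in each degree. Its rationalization is described, as a ring, by the normalizers of the abelian $p$-subgroups of rank at most $n$. For finite groups this is a $K(n)$-local form of the Segal conjecture, up to finite error. The proof rests on a finiteness theorem for the Morava stabilizer group with coefficients in any coherent sheaf on the stack of truncated $p$-divisible groups.

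\smallskip\noindent
Key words: $K(n)$-local sphere, classifying spaces, Segal conjecture, Igusa towers.\\
Mathematics Subject Classification 2020: 55P42, 55R35, 55Q55, 14G45.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and Statements of Results}

Fix a prime $p$ and a height $n\ge1$. Put $\bS=L_{K(n)}S^0$, and write $\bS^*(Y)$ for the unreduced cohomology theory it represents. By a theorem of Barthel, Schlank, Stapleton and Weinstein \cite{BSSW}, the ring $\Lambda^*=\bS^*(\mathrm{pt})\otimes\Q$ is an exterior $\Q_p$-algebra on classes of degrees $1,3,\dots,2n-1$. For a group $G$ let $\cA_n(G)$ be the set of conjugacy classes of finite abelian $p$-subgroups of rank at most $n$, including the trivial one. We prove:

\begin{theorem}[Main result]\label{main}
Let $G$ be a discrete group with a finite $G$-$CW$-model for $\underline EG$.
\begin{enumerate}
\item For every $i\in\Z$ the $\Z_p$-modules $\bS^i(BG)$ and $\pi_iL_{K(n)}BG_+$ are finitely generated.
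\item There is an isomorphism of graded rings
\[
\bS^*(BG)\otimes\Q\;\cong\;\prod_{(A)\in\cA_n(G)}H^*(BN_GA;\Q_p)\otimes_{\Q_p}\Lambda^*,
\]
where $N_GA$ is the normalizer of $A$.
\item All mod $p$ homotopy groups of the $E(n)$-localization $L_nBG_+$ are finite.
\end{enumerate}
\end{theorem}

Thus each group $\bS^i(BG)$ is determined up to a finite direct summand. Here $\underline EG$ is the $G$-$CW$-complex whose $H$-fixed set is contractible for finite $H$ and empty otherwise. Finite models exist for hyperbolic groups, arithmetic groups, mapping class groups and $\mathrm{Out}(F_r)$; see \cite{Lu}. Theorem~\ref{main} is proved in Section~\ref{sec:main}.

The essential case is that of a finite group. The Segal conjecture, proved by Carlsson \cite{Ca}, identifies the stable cohomotopy of its classifying space with a completed Burnside ring. In Section~\ref{sec:finite} we obtain the following version at height $n$.

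\begin{theorem}[Finite groups]\label{finite}
Let $H$ be a finite group with Burnside ring $\mathrm{Burn}(H)$. Then $\bS^i(BH)$ is a finitely generated $\Z_p$-module of rank $|\cA_n(H)|\cdot\dim\Lambda^i$. The canonical map
\[
\mathrm{Burn}(H)\otimes\Z_p\to\bS^0(BH)
\]
has finite cokernel. An element has image of finite order if and only if its number of $A$-fixed points is zero for all $(A)\in\cA_n(H)$.
\end{theorem}

The finiteness assertions come from a theorem about formal groups. Let $k$ be a sufficiently large finite field. Let $S=k[[u_1,\dots,u_{n-1}]]$ be the Lubin--Tate ring modulo $p$, with maximal ideal $\m$ and universal $p$-divisible group $\X$. Let $\G$ be the Morava stabilizer group, without its Galois part. We call an $S$-module \emph{geometric} if, for some $m$, it is the pullback along $\X[p^m]$ of a coherent sheaf on the stack of truncated $p$-divisible groups of level $m$. Such a module carries a semilinear $\G$-action. Examples are the powers of the line bundle $\omega$ of invariant differentials and the ring of functions on $\X[p^m]$.

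\begin{theorem}[Finiteness for geometric coefficients]\label{alg}
For every geometric module $M$ and every $i$, the continuous hypercohomology group $H^i(\G;R\Gamma_\m M)$ is finite.
\end{theorem}

The model for Theorem~\ref{main}(b) is L\"uck's formula for $K^*(BG)\otimes\Q$ \cite{Lu}. It was carried over to Morava $E$-theory by L\"uck, Patchkoria and Schwede \cite{LPS}, using the characters of Hopkins, Kuhn and Ravenel \cite{HKR}. Integral $K$-theory, stable cohomotopy and chromatic duality for infinite groups are treated in \cite{JL}, \cite{Lu2} and \cite{HP}.

For the trivial group, (b) is the theorem of \cite{BSSW}, and (a) is a question of Hovey and Strickland answered in the recent preprint \cite{OA}. We claim no priority for that case. Our proof does not use \cite{OA}. Finiteness for the sphere gives no evident control over $BH$, which is an infinite complex, and even invertible $K(n)$-local spectra can have homotopy groups that are not finitely generated \cite[Section~15.2]{HS}. The main new point of this paper is the finiteness for all $H$. The rank for finite groups is a short consequence of \cite{BSSW} and \cite{HKR}. It belongs to the character theory with general $K(n)$-local coefficients developed by Ragimov \cite{Ra}, and we include a proof without claiming it as new.

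Theorem~\ref{alg} is proved by descending induction over the height strata of $\Spec S$. The perfection of a stratum is related to extensions of vector bundles on the Fargues--Fontaine curve. This is a form of the isomorphism of the two towers, whose use in chromatic homotopy theory is due to \cite{BSSW} and, in coheight one, to \cite{BMR}. It shows that cohomology becomes finite once Frobenius is inverted. To undo the inversion we use the infinitesimal automorphisms of the Igusa tower, in the form introduced by Caraiani and Scholze \cite{CS}.

The sections are:

\medskip
\begin{tabular}{ll}
\ref{sec:strata}. & Local Cohomology and the Height Strata\\
\ref{sec:perf}. & The Cohomology of the Perfected Strata\\
\ref{sec:deperf}. & Descent from the Perfection\\
\ref{sec:finite}. & The Cohomotopy of the Classifying Space of a Finite Group\\
\ref{sec:main}. & Proof of the Main Result\\
\ref{sec:ex}. & Examples and Further Remarks\\
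& References
\end{tabular}

\section{Local Cohomology and the Height Strata}\label{sec:strata}

Let $k$ have $q$ elements and contain $\F_{p^h}$ for all $h\le n$. On any $k$-algebra, $\varphi$ denotes the $q$-th power map. Let $\Gamma_h$ be the Honda formal group, with $[p](x)=x^{p^h}$. Its automorphism group $\G_h$ is the unit group of the maximal order in a division algebra $\Delta_h$, and $\G=\G_n$.

An \emph{equivariant module} is a finitely generated $S$-module $M$ with a continuous semilinear $\G$-action. The continuous cochains $C(\G^\bullet,M)$ define a quasi-coherent sheaf on the simplicial scheme $\Spec C(\G^\bullet,S)$. Let $D(M)$ be the complex, formed with Godement resolutions, which computes its cohomology with supports in the locus $\m=0$. Its cohomology groups $D^i(M)$ are the groups in Theorem~\ref{alg}, and there is a spectral sequence
\begin{equation}\label{ss}
H^a(\G;H^b_\m(M))\Longrightarrow D^{a+b}(M).
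\end{equation}
The functor $D$ is exact and $k$-linear. It is unchanged by restriction of scalars along $\varphi$, and there are cup products $D^i(M)\otimes H^j(\G;M')\to D^{i+j}(M\otimes_SM')$.

We shall work modulo finite groups in the following way. For a $k$-vector space $V$ put $V^\sharp=V^{**}/V$. This is an exact functor, and $V^\sharp=0$ if and only if $V$ is finite. If $\cV$ is a directed union of equivariant modules, define
\[
\oD(\cV)=\colim_{M\subseteq\cV}D(M)^\sharp ,
\]
where $M$ runs through the equivariant submodules. Then $\oD$ is an exact functor to non-negatively graded complexes. It commutes with directed unions and direct sums.

Let $\cM_m$ be the stack over $k$ of truncated $p$-divisible groups of level $m$, height $n$ and dimension one. We may always assume $m>n$. By \cite[Section~4]{Il}, it is a smooth algebraic stack of finite type, its geometric points extend to $p$-divisible groups, and $\X[p^m]$ is a versal deformation. In particular $\Spec S\to\cM_m$ is flat. The Hasse invariants define closed substacks $\cM_m^{\ge t}$ with pullback $S_t=S/(u_1,\dots,u_{t-1})$. The element $u_t$ comes from a section of $\omega^{p^t-1}$ on $\cM_m^{\ge t}$, whose zero locus is $\cM_m^{\ge t+1}$.

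\emph{Until the end of Section~\ref{sec:deperf} we fix $1\le t<n$} and put
\[
r=n-t,\qquad u=u_t,\qquad B=S_t[1/u],\qquad \X_t=\Gamma_t\times(\Q_p/\Z_p)^r .
\]
The automorphism group scheme of $\X_t$ is $\Pi=T\rtimes L_0$, where
\[
T=\lim_m\Gamma_t[p^m]^r,\qquad L_0=\G_t\times GL_r(\Z_p).
\]
Let $B_\infty$ be the $B$-algebra classifying isomorphisms $\X_t\cong\X$. It has commuting actions of $\G$ and $\Pi$. A \emph{lattice} in a $B$-module with $\G$-action is an equivariant submodule which generates it over $B$.

\begin{lemma}\label{torsor}
The algebra $B_\infty$ is a faithfully flat $\Pi$-torsor over $B$. For each finite dimensional representation $W$ of $\Pi$, the module $\cV(W)=(B_\infty\otimes_kW)^\Pi$ has a geometric lattice. Conversely, if $M$ is pulled back from a coherent sheaf on $\cM_m^{\ge t}$, then $M[1/u]\cong\cV(W)$ for some $W$.
\end{lemma}
\begin{proof}
The stack $\cM_m^{\ge t}\setminus\cM_m^{\ge t+1}$ has one point, and it is reduced because its flat cover $\Spec B$ is. So it is the classifying stack of $\mathrm{Aut}(\X_t[p^m])$. This gives the last assertion and, in the limit over $m$, the first. Every $W$ comes from a representation of $\mathrm{Aut}(\X_t[p^m])$ for some $m$. Extend the corresponding sheaf to a coherent sheaf on $\cM_m^{\ge t}$ and divide by its $u$-power torsion.
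\end{proof}

We need coordinates on this torsor. Drinfeld's deformation ring with level $p^m$ structure is regular, and the coordinates $x_{1,m},\dots,x_{n,m}$ of the basis are regular parameters \cite[Proposition~4.3]{Dr}. Dividing by the last $t$ of them gives a finite $S_t$-algebra
\[
S_{t,m}=k[[x_{1,m},\dots,x_{r,m}]].
\]
For $m\ge1$ one obtains $S_{t,m+1}$ from $S_{t,m}$ by adjoining variables $x_{i,m+1}$ subject to $[p](x_{i,m+1})=x_{i,m}$. The $B$-algebra $S_{t,m}[1/u]$ classifies maps $(\Z/p^m)^r\to\X[p^m]$ which induce an isomorphism with the \'etale quotient \cite[Section~II.2]{HT}.

\begin{lemma}\label{perfect}
The rings $\bigcup_mS_{t,m}$ and $B_\infty$ are perfect.
\end{lemma}
\begin{proof}
Let $N$ be the module of differentials of $S_{t,m+1}$ spanned by $dS_{t,m}$. It is generated by the $dx_{i,m}$. Now $x_{i,m}$ is a power series in $x_{i,m+1}^p$ over $S_t$ without constant term. So Nakayama's lemma gives $N=0$, and $S_{t,m}$ consists of $p$-th powers in $S_{t,m+1}$. Finally, $B_\infty$ is an ind-\'etale $\G_t$-torsor over $\bigcup_mS_{t,m}[1/u]$.
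\end{proof}

Put $B_0=B_\infty^T$. This is the Igusa tower, an ind-\'etale $L_0$-torsor over $B$. For an open subgroup $L\subseteq L_0$ the algebra $B_0^L$ is finite \'etale over $B$ and of the form $\cV(W)$.

\section{The Cohomology of the Perfected Strata}\label{sec:perf}

This section is devoted to the proof of:

\begin{theorem}[Finiteness after inverting Frobenius]\label{geom}
Let $L\subseteq L_0$ be open, and let $J\subseteq B_0^L$ be a lattice with $J\cdot J\subseteq uJ$. Then for every $i$ the colimit of
\[
D^i(J)\xrightarrow{\varphi}D^i(J)\xrightarrow{\varphi}\cdots
\]
is finite.
\end{theorem}

Let $F\supseteq k$ be the tilt of $\mathbb C_p$, and let $\varpi=p^\flat$. We use the length $\lambda$ of $\cO_F$-modules defined by the valuation \cite{NR}, normalized by $\lambda(\cO_F/\varpi)=1$. It takes values in $[0,\infty]$, is additive in exact sequences, is continuous for directed unions, and vanishes on almost zero modules. Hence we may ignore almost zero modules, and we do so throughout.

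In this section a \emph{space} is a locally spatial diamond which is partially proper over $F$ \cite{Sch3}. We write $R\Gamma_c(Z)$ for its \'etale cohomology with quasicompact supports and coefficients in $\cO^+/\varpi$. If a profinite group $P$ acts on $Z$, let $R\Gamma_c([Z/P])$ be the totalization of $R\Gamma_c(Z\times P^\bullet)$. We use three standard properties.
\begin{itemize}
\item[(C1)] An open subspace and its closed complement give an exact triangle.
\item[(C2)] There are Hochschild--Serre spectral sequences, and $H^*_c(Z)$ is a discrete $P$-module. If $Z\to Z'$ is a torsor under a closed normal subgroup $P'$, then $[Z/P]$ and $[Z'/(P/P')]$ have the same cohomology.
\item[(C3)] If $f\colon Z'\to Z$ is \'etale, then $R\Gamma_c(Z')=R\Gamma_c(Z;f_!\cO^+/\varpi)$. The functor $R\Gamma_c(Z;-)$ commutes with filtered colimits of sheaves.
\end{itemize}
These do not require coefficients prime to $p$. They hold because $\cO^+/\varpi$ is almost acyclic on affinoid perfectoid spaces and turns cofiltered limits of such spaces into colimits; see \cite{Sch3} and, for a full formalism, \cite{Ma}.

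Let $R$ be a finite $S$-algebra, or the ring of continuous maps from a profinite set to one. Let $Z(R)$ be the space whose points in a perfectoid pair $(A,A^+)$ over $F$ are the $k$-algebra maps $R\to A^+$ sending $\m$ into the set $A^{\circ\circ}$ of topologically nilpotent elements.

\begin{lemma}\label{tube}
There is a natural equivalence $R\Gamma_c(Z(R))\simeq R\Gamma_\m(R_{\mathrm{perf}})\otimes_k\cO_F/\varpi$.
\end{lemma}
\begin{proof}
Let $R'$ be the $\varpi$-adic completion of $R_{\mathrm{perf}}\otimes_k\cO_F$. Its generic fibre $Y$ is affinoid perfectoid and contains $Z(R)$ as an open subset. Put
\[
Y_j=\bigcup_i\{|u_i|^{p^j}\ge|\varpi|\},\qquad Y_\infty=\bigcup_i\{|u_i|=1\}.
\]
The sets $Y\setminus Y_j$ are cofinal among the quasicompact closed subsets of $Z(R)$. So $R\Gamma_c(Z(R))$ is the fibre of $R\Gamma(Y)\to\colim_jR\Gamma(Y_j)$.

By \cite[Lemma~6.4]{Sch1}, the bounded functions on $\{|u_i|^{p^j}\ge|\varpi|\}$ are obtained from $R'$ by adjoining the $p$-power roots of $\varpi^{1/p^j}/u_i$ and completing. Modulo $\varpi$, the colimit over $j$ is almost $R'[1/u_i]/\varpi$. The same applies to intersections. Hence $\colim_jR\Gamma(Y_j)\to R\Gamma(Y_\infty)$ is an equivalence. Moreover, specialization identifies the target with the \v Cech complex of $R'/\varpi$ on the complement of $\m=0$. These maps depend only on $R$ and the ideal $\m R$.
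\end{proof}

Let $Z^\circ\subseteq Z(S_t)$ be the locus $u\neq0$. It is the perfection of an open polydisc minus a hyperplane, so it is connected. Let $Z_\infty\to Z^\circ$ be the $L_0$-torsor defined by $B_0$. We describe $Z_\infty/\G$ with the following facts about the Fargues--Fontaine curve \cite[Chapters~II and~III]{FS}.

Over a geometric point, every bundle is a sum of the stable bundles $\cO(a)$, $a\in\Q$. For a family which is fibrewise $\cO(1/h)$, the isomorphisms with $\cO(1/h)$ form a $\Delta_h^\times$-torsor. The sheaf of sections of $\cO(1/h)$ is the universal cover $\widetilde\Gamma_h=\lim_p\Gamma_h$. The sheaf $N$ of extensions of $\cO(1/t)$ by $\cO$ is a space, and
\begin{equation}\label{neg}
N\cong(\mathbb A^1_{\mathbb C_p})^\diamond/\Q_{p^t},
\end{equation}
since $\cO(-1/t)$ is the direct image of $\cO(-1)$ from the curve for the unramified extension $\Q_{p^t}$. We also use that taking sections is a fully faithful functor from families of bundles to sheaves of $\Q_p$-modules \cite[Section~3]{AL}.

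For a sheaf $V$ of $\Q_p$-modules, let $\Inj_r(V)\subseteq V^r$ consist of the tuples which are linearly independent at every geometric point.

\begin{proposition}\label{towers}
There is an $L_0$-equivariant $\G$-torsor $Z_\infty\to\Inj_r(N)$.
\end{proposition}
\begin{proof}
Let $\cE$ be the sheaf of exact sequences
\[
0\to\cO^r\to\cO(1/n)\to\cO(1/t)\to0 .
\]
Over a geometric point, an extension of $\cO(1/t)$ by $\cO^r$ has degree one and non-negative slopes. It is therefore $\cO(1/n)$ exactly if it has no non-zero map to $\cO$, that is, if its class lies in $\Inj_r(N)$. So $\cE\to\Inj_r(N)$ is a $\Delta_n^\times$-torsor.

Next take $r$ independent sections of $\cO(1/n)$. The sheaf they generate has non-negative slopes, and its saturation has degree at most zero by stability. So they span a subbundle $\cO^r$. The quotient has positive slopes and degree one, and hence is $\cO(1/t)$. Thus $\cE\to\Inj_r(\widetilde\Gamma_n)$ is a $\Delta_t^\times$-torsor.

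The determinant of a sequence is an automorphism of $\cO(1)$, that is, an element of $\Q_p^\times$. Its valuation is a locally constant function $\nu\colon\cE\to\Z$. The groups $\Delta_n^\times$ and $\Delta_t^\times$ change $\nu$ by the valuation of the reduced norm, up to sign. So each fibre of $\nu$ is a $\G$-torsor over $\Inj_r(N)$ and a $\G_t$-torsor over $\Inj_r(\widetilde\Gamma_n)$. We show that $Z_\infty$ is such a fibre.

First we identify $Z_\infty/\G_t$. For a deformation $X$ of $\Gamma_n$ over $A^+$, the map $(x_m)\mapsto\lim x_m^{p^{nm}}$ is the canonical isomorphism $\lim_pX(A^{\circ\circ})\cong\widetilde\Gamma_n(A)$. Let $\widehat S$ be the $\m$-adic completion of $\bigcup_mS_{t,m}$. As in \cite{We}, consider
\[
\theta\colon k[[X_1^{1/p^\infty},\dots,X_r^{1/p^\infty}]]\to\widehat S,\qquad X_i\mapsto\lim_mx_{i,m}^{p^{nm}} .
\]
We have $\theta(X_i^{1/p^{nm}})\equiv x_{i,m}$ modulo $\m$. The ideal $\mathfrak a=(x_{1,2},\dots,x_{r,2})$ defines the topology and $\m\subseteq\mathfrak a^2$. So $\mathfrak a$ is generated by the $\theta(X_i^{1/p^{2n}})$. For $m\ge2$ we have
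\[
S_{t,m}/\mathfrak a=k[x_{1,m},\dots,x_{r,m}]/(x_{i,m}^{p^{n(m-2)}}),
\]
so $\theta$ is bijective modulo the $X_i^{1/p^{2n}}$. Since $S_{t,m}$ is flat over $S_{t,2}$, it is bijective on associated graded rings, and hence bijective.

At a geometric point, the sequences $(x_{i,m})_m$ generate the Tate module. So they are independent exactly if $u\ne0$. Over a perfect ring a basis of the \'etale quotient lifts uniquely. Hence $\theta$ gives $Z_\infty/\G_t\cong\Inj_r(\widetilde\Gamma_n)$.

A point of $Z_\infty$ also includes an isomorphism of formal groups $\psi(y)=\sum b_jy^j$ from $X$ to $\Gamma_t$ over $A$. Write $[p]_X(y)=V(y^{p^t})$ with $V\in A^+[[y]]$. Then $\psi(V(y))=\sum b_j^{p^t}y^j$. This is a monic equation for $b_j$ over $A^+[b_1,\dots,b_{j-1}]$, so all $b_j$ lie in $A^+$. Thus $\psi$ converges on $A^{\circ\circ}$ and induces a $\Q_p$-linear map $\widetilde\Gamma_n\to\widetilde\Gamma_t$ over $\Spa A$. This map is non-zero on each geometric fibre. It kills our $r$ sections, since $\Gamma_t(A^{\circ\circ})$ is torsionfree.

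By full faithfulness we get a fibrewise non-zero map $\cO(1/n)/\cO^r\to\cO(1/t)$. It is an isomorphism by stability. This defines a $(\G\times L_0)$-equivariant map $Z_\infty\to\cE$ over $\Inj_r(\widetilde\Gamma_n)$. The function $\nu$ descends from $Z_\infty$ to the connected space $Z^\circ$, so it is constant. The resulting map to a fibre of $\nu$ is a map of $\G_t$-torsors, and hence an isomorphism.
\end{proof}

Let $P$ be a compact $p$-adic Lie group acting on a space $Z$. Call $Z$ \emph{$P$-finite} if $H^i_c([Z/P'])$ has finite length for all $i$ and all open subgroups $P'\subseteq P$.

\begin{lemma}\label{conf}
The space $\Inj_r(N)$ is $(\G_t\times GL_r(\Z_p))$-finite for every $r\ge0$.
\end{lemma}
\begin{proof}
We start with three observations.

(i) The ring $k[[P]]$ is Noetherian by Lazard's theorem. So $\lambda(H^a(P;M))\le c_a\lambda(M)$ for discrete modules $M$, with constants depending only on $P$. In particular, $Z$ is $P$-finite if all $H^i_c(Z)$ have finite length.

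(ii) If $Z$ is $P$-finite and $P_1\to P$ has open image, then $Z$ is $P_1$-finite. Indeed, the cohomology groups of the kernel with coefficients in $k$ are finite. Each is fixed by an open normal subgroup of the image, and (C2) applies. The same argument works for open subgroups of $P_1$.

(iii) If $P_1\subseteq P$ is closed and $Z$ is $P_1$-finite, then $P\times_{P_1}Z$ is $P$-finite. This follows from (C2), since an open subgroup of $P$ has finitely many orbits on $P/P_1$.

The groups $H^i(\mathbb P^r_{\mathbb C_p};\cO^+/p)$ have finite length by \cite[Theorem~5.1]{Sch2}. By (C1) so do the groups $H^i_c(\mathbb A^r)$. By (i), the lengths of $H^i_c(\mathbb A^r/p^{-m}\Z_{p^t}^r)$ are bounded independently of $m$. By \eqref{neg} there are \'etale coverings $f_m\colon\mathbb A^r/p^{-m}\Z_{p^t}^r\to N^r$. The colimit of their geometric fibres is a point, so $\colim_mf_{m!}\cO^+/\varpi=\cO^+/\varpi$. By (C3), $H^i_c(N^r)$ has finite length. Hence $N^r$ is $L_0$-finite.

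The tuples of rank at most $j$ form the closed subspace $GL_r(\Z_p)\cdot N^j$ of $N^r$. The tuples of rank exactly $j$ form the space $GL_r(\Z_p)\times_{P_j}\Inj_j(N)$, where $P_j$ is a parabolic subgroup acting through $GL_j(\Z_p)$. To see this, note that the evident map is proper and bijective on geometric points. By induction on $r$ and by (ii) and (iii), these strata are $L_0$-finite for $j<r$. Now apply (C1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
The ring $R=S_t+J$ is finite over $S_t$, and $R[1/u]=B_0^L$. So $Z(R)\setminus Z(R/u)=Z_\infty/L$. Since $J^2\subseteq uR$ and $u^cR\subseteq J$ for some $c$, the kernel of $R_{\mathrm{perf}}\to(R/u)_{\mathrm{perf}}$ is $\colim_\varphi J$. Apply Lemma~\ref{tube} to $C(\G^\bullet,R)$ and $C(\G^\bullet,R/u)$. With (C1), (C2) and Proposition~\ref{towers} we obtain
\[
\bigl(\colim_\varphi D^i(J)\bigr)\otimes_k\cO_F/\varpi\;\cong\;H^i_c([Z_\infty/(\G\times L)])\;\cong\;H^i_c([\Inj_r(N)/L]).
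\]
The length of the left side is the $k$-dimension of the colimit. The length of the right side is finite by Lemma~\ref{conf}.
\end{proof}

\section{Descent from the Perfection}\label{sec:deperf}

Theorem~\ref{geom} says nothing about classes killed by a power of Frobenius. We now show that there are only finitely many of them. Consider the statement
\begin{itemize}
\item[$(\mathrm F_t)$] All groups $D^i(M)$ are finite whenever $M$ is pulled back from a coherent sheaf on some $\cM_m$ with set-theoretic support in $\cM_m^{\ge t}$.
\end{itemize}

\begin{proposition}\label{vanish}
If $(\mathrm F_{t+1})$ holds, then $\oD^i(B_\infty)=0$ for all $i$.
\end{proposition}

We assume $(\mathrm F_{t+1})$ until this is proved. If $M$ is a geometric lattice, then so is $u^cM\cong M\otimes\omega^{-c(p^t-1)}$ for every $c\in\Z$. Applying $(\mathrm F_{t+1})$ to the quotients $u^cM/u^{c+1}M$ gives
\begin{equation}\label{lattice}
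D^i(M)^\sharp\cong\oD^i(M[1/u]).
\end{equation}
For each open $L\subseteq L_0$ choose a geometric lattice $J_L\subseteq B_0^L$. After multiplying by a power of $u$ we have $J_L\cdot J_L\subseteq uJ_L$. By Theorem~\ref{geom},
\begin{equation}\label{nil}
\bigcup_m\ker(\varphi^m)\ \text{ has finite index in }\ D^i(J_L).
\end{equation}

Write $q=p^{te}$, so that the $q$-Frobenius of $T$ is multiplication by $p^e$. By Lemma~\ref{perfect}, $\varphi$ is an automorphism of $\Spec B_\infty$. It satisfies $\varphi(gz)=(p^eg)\varphi(z)$ for $g\in T$. Therefore
\[
B_m:=\varphi^{-m}(B_0)=B_\infty^{p^{em}T},\qquad B_\infty=\bigcup_mB_m .
\]
The map $\varphi^m$ identifies $\oD^i(B_m^L)$ with $D^i(J_L)^\sharp$. Under these identifications, the inclusion $B_m^L\subseteq B_{m+1}^L$ induces $\varphi$.

We define $H^s(\G;B_0)$ as the colimit over equivariant submodules.

\begin{lemma}\label{cup}
Let $\tau\colon B_1\to B_0$ be $B_0$-linear and $\G$-equivariant, and put $\kappa=\tau\circ\varphi^{-1}$. If $\mu\in H^s(\G;B_0)$ satisfies $\kappa(\mu)=\mu$, then cup product with $\mu$ is zero on $\oD^*(B_0)$.
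\end{lemma}
\begin{proof}
We have $B_1=B_0\otimes_BB^{1/q}$, and $B^{1/q}$ is finite over $B$. So $\kappa$ preserves $B_0^L$ for all small $L$. It satisfies $\kappa(\varphi(a)b)=a\kappa(b)$. Choose $d$ with $\kappa(J_L)\subseteq u^{-d}J_L$. Then $\kappa(u^{-c}J_L)\subseteq u^{-\lceil c/q\rceil-d}J_L$, so $\kappa$ preserves $\Omega=u^{-c}J_L$ for large $c$. Note that $J_L\cdot\Omega\subseteq\Omega$.

For all small $L$, and $c$ large depending on $L$, the class $\mu$ lifts to a $\kappa$-fixed class in $H^s(\G;\Omega)$. For $x\in D^i(J_L)$ and all $m$ we get
\[
x\cup\mu=\kappa^m\bigl(\varphi^m(x)\cup\mu\bigr)\quad\text{in }D^{i+s}(\Omega).
\]
By \eqref{nil}, cup product with $\mu$ has finite image. By \eqref{lattice} it is zero on $\oD^i(B_0^L)$. Pass to the colimit over $L$.
\end{proof}

Suppose now that $t\ge2$, and put $s=r(t-1)$. The dual $p$-divisible group of $\Gamma_t^r$ is connected of dimension $s$. So the algebra dual to $\cO(T)$ is $k[[y_1,\dots,y_s]]$, with maximal ideal $\n$. It acts on $B_\infty$ by $B_0$-linear $\G$-equivariant operators.

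Let $K_m$ be the Koszul cochain complex of $B_\infty$, in degrees $0,\dots,s$, for the regular sequence $y^{(m)}=[p^{em}]^*y$. It is a resolution of $B_m$. Indeed, after the faithfully flat base change $B_0\to B_\infty$, the module $B_\infty$ becomes a sum of copies of $\cO(T)$, which is the injective hull of $k$. The map $\varphi$ is an isomorphism of complexes $K_{m+1}\to K_m$.

Since $[p]$ has zero differential, $y^{(m+1)}$ is obtained from $y^{(m)}$ by a matrix with entries in $\n$. The minors of this matrix define $B_0$-linear chain maps
\[
\mathrm{res}\colon K_m\to K_{m+1},\qquad \mathrm{tr}\colon K_{m+1}\to K_m .
\]
The first is the identity in degree $0$, and the second is the identity in degree $s$. In all other degrees they are given by matrices with entries in $\n$.

\begin{lemma}\label{onto}
For $t\ge2$ the map $\oD^j(B_0)\to\oD^j(B_\infty)$ is surjective for every $j$. In particular, $\n$ annihilates $\oD^j(B_\infty)$.
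\end{lemma}
\begin{proof}
Assume this in degrees less than $j$. Consider the spectral sequence
\[
E_1^{a,b}=\oD^b(K_m^a)\Longrightarrow\oD^{a+b}(B_m).
\]
The map $\mathrm{res}$ is zero on $E_1^{a,b}$ for $a\ge1$ and $b<j$. Hence, for $i\le j$, the kernel of $\oD^i(B_m)\to\oD^i(B_\infty)$ dies in $\oD^i(B_{m+s})$. By the induction hypothesis this kernel is $\oD^{i-1}(Q_m)$, where $Q_m=B_\infty/B_m$. So $\oD^i(Q_m)\to\oD^i(Q_{m+s})$ is zero for $i<j$.

Fix $L$. By Galois descent along $B_0^L\to B_0$, the locally constant cochains $C(L^\bullet,Q_m)$ resolve $Q_m^L=B_\infty^L/B_m^L$. Each term is a direct sum of copies of $Q_m$. The resulting first quadrant spectral sequence shows that $\oD^{j-1}(Q_0^L)\to\oD^{j-1}(Q_l^L)$ is zero for $l=sj$. Thus an element of $\oD^j(B_0^L)$ which dies in $\oD^j(B_\infty^L)$ already dies in $\oD^j(B_l^L)$.

Put $V=D^j(J_L)$. By the last statement $\ker(\varphi^{l+1})/\ker(\varphi^l)$ is finite. That is, $\varphi$ has finite kernel on $\varphi^lV$, say of dimension $d$. The $\varphi$-power torsion of $\varphi^lV$ is an increasing union of finite subspaces, on each of which $\varphi$ has cokernel of dimension at most $d$. This torsion has finite index by \eqref{nil}. So $\varphi$ has finite cokernel on $\varphi^lV$, and
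\[
(\varphi^lV)^\sharp=(\varphi^{l+m}V)^\sharp\quad\text{for all }m .
\]
This says that $\oD^j(B_m^L)$ and $\oD^j(B_0^L)$ have the same image in $\oD^j(B_{m+l}^L)$. Taking colimits over $m$ and $L$ proves the claim in degree $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vanish}]
If $t=1$, then $T$ is diagonalizable. Apply Lemma~\ref{cup} to the projection $\tau$ onto the $T$-invariants and to $\mu=1$. This gives $\oD^*(B_0)=0$. Hence $\oD^*(B_m)=0$ for all $m$, and $\oD^*(B_\infty)=0$.

Let $t\ge2$. The inclusion of the top term $B_\infty[-s]\to K_m$ induces
\[
\iota_m\colon\oD^i(B_\infty)\to\oD^{i+s}(B_m).
\]
It also sends $1\in H^0(\G;B_\infty)$ to a class $\mu_m\in H^s(\G;B_m)$, and $\varphi(\mu_1)=\mu_0$. Let $\tau\colon B_1\to B_0$ be induced by $\mathrm{tr}$. As $\mathrm{tr}$ is the identity on the top term, $\tau(\mu_1)=\mu_0$. So cup product with $\mu_0$ vanishes by Lemma~\ref{cup}. Since $K_0$ is $B_0$-linear, this cup product is, up to sign, the composite of $\oD^i(B_0)\to\oD^i(B_\infty)$ with $\iota_0$. By Lemma~\ref{onto} we get $\iota_0=0$. Transport by $\varphi$ gives $\iota_m=0$ for all $m$.

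On the other hand, $\iota_s$ is injective. Its kernel is the image of the boundary map from the cohomology of $\oD(K_s')$, where $K_m'=K_m/B_\infty[-s]$. This boundary map factors through $\mathrm{tr}^s\colon K'_s\to K'_0$. By Lemma~\ref{onto}, $\mathrm{tr}$ induces zero on $\oD^*$ of each of the $s$ terms of $K'_m$. So $\mathrm{tr}^s$ is zero on total cohomology. Being both zero and injective, $\iota_s$ has trivial source.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
We must prove $(\mathrm F_1)$. The statement $(\mathrm F_n)$ holds, because its modules are finite and $\G$ is a compact $p$-adic Lie group. Assume $(\mathrm F_{t+1})$. Since $\Spec S\to\cM_m$ is flat, filtering the sheaf reduces $(\mathrm F_t)$ to sheaves on $\cM_m^{\ge t}$ without $u$-torsion. Then $M$ is a lattice in some $\cV(W)$. By Lemma~\ref{torsor} and faithfully flat descent, $\cV(W)$ has a resolution with terms
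\[
\cV(W)\otimes_BB_\infty^{\otimes_B(a+1)}\cong B_\infty\otimes_kW\otimes_k\cO(\Pi)^{\otimes a},\qquad a\ge0 .
\]
On the right $\G$ acts only on $B_\infty$. Proposition~\ref{vanish} gives $\oD^*(\cV(W))=0$. By \eqref{lattice} all $D^i(M)$ are finite.
\end{proof}

\section{The Cohomotopy of the Classifying Space of a Finite Group}\label{sec:finite}

Let $E$ be Morava $E$-theory with residue field $k$, and let $\G^e$ be the extended stabilizer group. Put $E^\vee_*Y=\pi_*L_{K(n)}(E\wedge Y)$, and let $M_nY$ be the fibre of $L_nY\to L_{n-1}Y$. By the theorem of Hopkins and Ravenel \cite[Chapter~8]{Rav}, the descent spectral sequences used below have a horizontal vanishing line on a finite page. In particular they give finite filtrations.

\begin{lemma}\label{mono}
Suppose that $E^\vee_*Y$ is finitely generated free over $E_*$, and that $E^\vee_jY/p$ is geometric for all $j$. Then all homotopy groups of $M_nY/p$ are finite.
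\end{lemma}
\begin{proof}
Up to a shift, $E_*(M_nY/p)$ is $H^{n-1}_\m(E^\vee_*Y/p)$. The other local cohomology groups of this free $S$-module vanish. By Morava's change of rings theorem, the $E$-based Adams spectral sequence has $E_2$-term $H^*(\G^e;E_*(M_nY/p))$. It is finite in each bidegree by \eqref{ss} and Theorem~\ref{alg}, since $\G$ has finite index in $\G^e$.
\end{proof}

\begin{proposition}\label{fg}
For a finite group $H$, the $\Z_p$-modules $\bS^i(BH)$ and $\pi_iL_{K(n)}BH_+$ are finitely generated, and the groups $\pi_i(M_nBH_+/p)$ are finite.
\end{proposition}
\begin{proof}
The spectrum $L_{K(n)}BH_+$ is equivalent to its dual $\bS^{BH}$ \cite[Section~8]{HS}. By the nilpotence theorem of Mathew, Naumann and Noel \cite[Section~5]{MNN}, $\bS^{BH}$ lies in the thick subcategory generated by the $\bS^{BA}$ for abelian $p$-subgroups $A\subseteq H$. So we may assume that $H=A$ is an abelian $p$-group. Then $E^*(BA)$ is even and free, and $E^0(BA)/p$ is the ring of functions on $\Hom(A^*,\X)$ \cite[Section~5]{HKR}. This module and its dual are geometric, and so is $E_2/p=\omega$. Lemma~\ref{mono} now gives the last assertion.

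Let $I$ be the Brown--Comenetz dual of $M_nS^0$. By the theorem of Gross and Hopkins \cite{St}, $I$ is $K(n)$-locally invertible, and $E^\vee_*I$ is a shift of $E_*\otimes_{E_0}\Omega^{n-1}_{E_0/W(k)}$. The Kodaira--Spencer isomorphism $\Omega^1_{S/k}\cong\omega_\X\otimes\omega_{\X^\vee}$ shows that $E^\vee_*I/p$ is geometric. So Lemma~\ref{mono} applies to $Y=BA_+\wedge I$. The Brown--Comenetz dual of $M_nY/p$ is
\[
F(Y/p,I)\simeq\Sigma^{-1}\bS^{BA}/p .
\]
Hence $\bS^{BA}/p$ has finite homotopy groups. As $\bS^{BA}$ is $p$-complete, its homotopy groups are finitely generated over $\Z_p$.
\end{proof}

It remains to find the ranks. For the rest of this section $E$ has residue field $\overline\F_p$, as in \cite{BSSW}. Put $R=E_0$ and $U=GL_n(\Z_p)$, with principal congruence subgroups $U_m$. Drinfeld's ring $R_m$ of level $p^m$ is finite free over $R$, and Galois with group $U/U_m$ after inverting $p$. Let $\mathrm{LT}_m$ be its generic fibre, and let $\mathcal H$ be Drinfeld's symmetric space over $\Q_p$. Write $\cC(-)$ for condensed pro-\'etale cohomology with coefficients in $\widehat\cO^+$. Call a map of complexes an \emph{isogeny} if each cohomology group of its cofibre is killed by a power of $p$.

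We quote two results from \cite[Sections~3.9 and~6]{BSSW}. First, $\lim_m\mathrm{LT}_m$ is a $U$-equivariant pro-\'etale $\G^e$-torsor over $\mathcal H$. By descent this gives
\begin{equation}\label{two}
\cC(\mathrm{LT}_m)^{h\G^e}\simeq\cC(\mathcal H)^{hU_m}.
\end{equation}
Second, the structure maps extend to equivariant isogenies of algebras
\begin{equation}\label{eps}
R[\varepsilon]\to\cC(\mathrm{LT}_0),\qquad\Z_p[\varepsilon]\to\cC(\mathcal H),
\end{equation}
where $\varepsilon$ is an invariant exterior class of degree one.

\begin{lemma}\label{level}
The map $H^*(\G^e;R)\otimes\Q\to H^*(\G^e;R_m)\otimes\Q$ is bijective.
\end{lemma}
\begin{proof}
Let $(b_i)$ be an $R$-basis of $R_m$, and let $(b_i^*)$ be the dual basis for the trace form. Choose $c$ with $p^cb_i^*\in R_m$ for all $i$. Let $f\colon\mathrm{LT}_m\to\mathrm{LT}_0$ be the finite \'etale projection. A local section $z$ of $f_*\widehat\cO^+$ equals $\sum_i\mathrm{trace}(zb_i^*)b_i$, and traces of integral elements are integral. So the injection $R_m\otimes_R\widehat\cO^+\to f_*\widehat\cO^+$ has cokernel killed by $p^c$. Together with \eqref{eps}, this shows that $R_m[\varepsilon]\to\cC(\mathrm{LT}_m)$ is an isogeny.

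Homotopy fixed points preserve isogenies of bounded below complexes. So \eqref{two} and \eqref{eps} give
\[
H^*(\G^e;R_m)[\varepsilon]\otimes\Q\cong H^*(U_m;\Q_p)[\varepsilon].
\]
By Lazard's theorem $H^*(U_m;\Q_p)=H^*(\mathfrak{gl}_n;\Q_p)$ for all $m\ge0$. Thus $H^i(\G^e;R_m)\otimes\Q$ has finite dimension independent of $m$. The map in question is injective because of the trace.
\end{proof}

\begin{proposition}\label{rank}
For a finite group $H$ there is a ring isomorphism $\bS^0(BH)\otimes\Q\cong\map(\cA_n(H),\Q_p)$, natural in $H$. The product map
\[
(\bS^0(BH)\otimes\Q)\otimes_{\Q_p}\Lambda^*\to\bS^*(BH)\otimes\Q
\]
is bijective.
\end{proposition}
\begin{proof}
Let $\mathcal L$ be the $U$-set of conjugacy classes of homomorphisms $\Z_p^n\to H$. Two epimorphisms from $\Z_p^n$ to the same finite group differ by an element of $U$. Hence $\mathcal L/U=\cA_n(H)$.

By \cite[Theorem~C]{HKR}, $E^j(BH)\otimes\Q$ vanishes for odd $j$. For even $j$ and large $m$, the character map
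\[
E^j(BH)\to\map(\mathcal L,E^j\otimes_RR_m)^U
\]
is a rational isomorphism. It is built from restriction maps, so it is multiplicative and $\G^e$-equivariant. Both sides are finitely generated over $R$, so it has an inverse up to a power of $p$. As $U$ acts through a finite group, we get
\[
H^*(\G^e;E^j(BH))\otimes\Q\cong\map\bigl(\mathcal L,H^*(\G^e;E^j\otimes_RR_m)\otimes\Q\bigr)^U .
\]
The central element $1+p^{m+1}$ of $\G^e$ acts on $E^j\otimes_RR_m$ by the scalar $(1+p^{m+1})^{\pm j/2}$. It acts trivially on cohomology, so the right side is zero for $j\ne0$. For $j=0$, Lemma~\ref{level} identifies it with $\map(\cA_n(H),H^*(\G^e;R)\otimes\Q)$.

Hence the multiplicative spectral sequence $H^*(\G^e;E^*(BH))\Rightarrow\bS^*(BH)$ of \cite{DH} is rationally concentrated in $j=0$. For the trivial group this says $H^*(\G^e;R)\otimes\Q=\Lambda^*$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
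The first assertion follows from Propositions~\ref{fg} and~\ref{rank}. We claim that a finite $H$-set $Y$ maps to the function $(A)\mapsto|Y^A|$. Pull $Y$ back along an epimorphism $(\Z/p^m)^n\to A$. An orbit which is not a point gives a transfer from a proper subgroup. This transfer is annihilated by the Euler class of a non-trivial character, and such Euler classes are invertible in $R_m[1/p]$. This proves the claim.

Counting fixed points identifies $\mathrm{Burn}(H)\otimes\Q$ with the functions on all conjugacy classes of subgroups. So our map is rationally surjective, with the stated rational kernel. Its cokernel is finite because the target is finitely generated.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

As in \cite{Lu}, we pass from finite to infinite groups by regarding Borel cohomology as a theory on proper $G$-$CW$-complexes. For such a complex $X$ put
\[
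X^{(n)}=\coprod_{(A)\in\cA_n(G)}N_GA\backslash X^A .
\]
This is the orbit space of the pairs $(A,x)$ with $x\in X^A$. So $(G/H)^{(n)}=\cA_n(H)$, and a cell $G/H\times D^d$ of $X$ contributes the cells $\cA_n(H)\times D^d$ to $X^{(n)}$.

\begin{theorem}[Finite proper complexes]\label{complex}
Let $X$ be a finite proper $G$-$CW$-complex. Then assertions (a) and (c) of Theorem~\ref{main} hold for $EG\times_GX$ in place of $BG$, and there is a natural ring isomorphism
\[
\bS^*(EG\times_GX)\otimes\Q\cong H^*(X^{(n)};\Q_p)\otimes_{\Q_p}\Lambda^* .
\]
\end{theorem}
\begin{proof}
The spectrum $L_nY/p$ has a finite filtration with quotients $M_hY/p$ for $1\le h\le n$. So the finiteness assertions follow from Proposition~\ref{fg}, at all heights, by induction over the cells.

Let $\Phi(X)$ be the rationalization of the commutative ring spectrum $\bS^{EG\times_GX}$. The homotopy groups of $\bS_\Q$ vanish in positive degrees. By Proposition~\ref{rank}, the connective cover of $\Phi(G/H)$ is therefore the discrete ring $\map((G/H)^{(n)},\Q_p)$. Discrete rings form an ordinary full subcategory of commutative ring spectra. So this identification is coherently natural on the category of orbits with finite isotropy.

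Restricting to $\Q$-valued functions and extending scalars gives a natural map of commutative $\bS_\Q$-algebras
\[
(\bS_\Q)^{(G/H)^{(n)}}\to\Phi(G/H).
\]
It is an equivalence by Proposition~\ref{rank}. The functors $X\mapsto(\bS_\Q)^{X^{(n)}}$ and $\Phi$ both turn finite homotopy colimits into limits. On finite complexes they therefore agree with the right Kan extensions of their restrictions to orbits, and so with each other. Now take homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{complex} to $X=\underline EG$, for which $EG\times_GX\simeq BG$. The group $N_GA$ acts on the contractible complex $X^A$ with finite isotropy groups. Hence the rings $H^*(N_GA\backslash X^A;\Q_p)$ and $H^*(BN_GA;\Q_p)$ are isomorphic.
\end{proof}

\section{Examples and Further Remarks}\label{sec:ex}

\begin{example}[Finite groups]
The algebra $\Lambda^*$ is concentrated in degrees $0,\dots,n^2$. So for every finite group $H$ the group $\bS^i(BH)$ is finite if $i<0$ or $i>n^2$. The rank of $\bS^0(B\Z/p^m)$ is $m+1$ at all heights. The rank of $\bS^0(B(\Z/p)^d)$ is the number of subspaces of $\F_p^d$ of dimension at most $n$.
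\end{example}

\begin{example}[$SL_3(\Z)$]
Up to conjugacy, the non-trivial abelian subgroups of prime power order in $SL_3(\Z)$ are two cyclic groups of each of the orders $2$, $3$ and $4$, and four Klein four-groups \cite{Ta}. The four-groups have finite normalizers. The group $SL_3(\Z)$ and the centralizers of the cyclic groups are rationally acyclic \cite[Section~7]{Lu}. Hence $\bS^i(BSL_3(\Z))$ is the sum of a finite group and a free $\Z_p$-module of rank $a\cdot\dim\Lambda^i$, where
\[
a=\begin{cases}5&p=2,\ n=1;\\ 9&p=2,\ n\ge2;\\ 3&p=3;\\ 1&p\ge5.\end{cases}
\]
\end{example}

\begin{remark}[Comparison with $K$-theory]
At height one the sphere is obtained from $p$-adic $K$-theory by taking homotopy fixed points of the Adams operations. In the formula of \cite{Lu}, these operations permute the generators of each cyclic $p$-subgroup. This explains why elements and centralizers there become subgroups and normalizers here. It also explains why our description of the ring structure needs no roots of unity.
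\end{remark}

\begin{remark}[Limits of the result]
Some hypothesis on $G$ is necessary. For the free product of infinitely many copies of $\Z/p$, the reduced group $\widetilde\bS^0(BG)$ is an infinite product of modules of rank one. Our argument also gives no bound for the order of the finite torsion subgroup of $\bS^i(BG)$, and we do not determine that subgroup.
\end{remark}

\end{document}
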